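\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}

\DeclareMathOperator{\ro}{ro}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\non}{non}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\bv}[1]{\llbracket #1\rrbracket}
\newcommand{\bM}{\mathbb M}
\newcommand{\bT}{\mathbb T}
\newcommand{\bB}{\mathbb B}
\newcommand{\bP}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fs}{\mathfrak s}

\begin{document}

\begin{center}
{\Large Preservation beyond $\aleph_2$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Abstract}
We iterate Mathias forcing for arbitrarily many steps, preserving the Laver
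property (section \ref{sec:short}) and all cofinalities (section
\ref{sec:long}). In particular no Cohen reals are added. It follows that the
Borel Conjecture is consistent with $\fb=\kappa$ for every regular
$\kappa\geq\aleph_2$, and that this can be forced over a model of CH whose reals
do not become Lebesgue null (section \ref{sec:BC}). The main result is
Theorem \ref{thm:main}; a table on page \pageref{table} compares the new models
with the classical ones.

Our starting point is the preservation theory for countable support iterations
in \cite{KS}. For cardinal characteristics, the Laver property and strong
measure zero sets we refer to \cite{BJ}.

\tableofcontents

\section{Notation and Basic Results}\label{sec:basic}

If $q\leq p$, then $q$ is the stronger condition. We identify conditions of $P$
with their images in the Boolean completion $\ro(P)$, and write $\bv\varphi$ for
the Boolean value of $\varphi$. Borel sets and maps are reinterpreted in
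extensions by their codes. The measure algebra of $(2^\theta,\Leb)$ is called
$\bB_\theta$.

``Almost all'' means all but finitely many, and $=^*$, $\subseteq^*$ have the
corresponding meaning. For $s,x\subseteq\omega$ we write $s\sqsubseteq x$ if $s$
is a finite initial segment of $x$. An infinite $x\subseteq\omega$ is enumerated
as $x(0)<x(1)<\dots$.

A \emph{width} is a nondecreasing unbounded $h:\omega\to\omega\setminus\{0\}$.
An \emph{$h$--slalom} is a sequence $S$ of sets with $|S(i)|\leq h(i)$. The
notations $f<g$, $f\in S$ and $T\subseteq S$ are meant pointwise, for all $i$.
An extension of $V$ has the \emph{Laver property} if for every width $h\in V$,
every function that is bounded by a function of $V$ belongs to an $h$--slalom of
$V$. Such an extension contains no Cohen and no random real over $V$
(see \cite{BJ}).

A set $X\subseteq 2^\omega$ has \emph{strong measure zero} if for every infinite
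$x\subseteq\omega$ there are $\sigma_n\in 2^{x(n)}$ such that each $z\in X$
extends infinitely many $\sigma_n$. The \emph{Borel Conjecture} (BC) says that
all such sets are countable.

\subsection*{Mathias Forcing}

A nonprincipal ultrafilter $U$ on $\omega$ is \emph{Ramsey} if every sequence of
sets $X_k\in U$ has a \emph{diagonal} in $U$, i.e.\ a set $A$ with
$A\setminus(k+1)\subseteq X_k$ for all $k\in A$.

The forcing $\bM_U$ consists of the pairs $(s,A)$ with
$s\in[\omega]^{<\omega}$ and $A\in U$. We set $(s',A')\leq(s,A)$ if
$s\sqsubseteq s'\subseteq s\cup A$ and $A'\subseteq A$. If $x$ is the generic
real, then $(s,A)$ is in the generic filter iff $s\sqsubseteq x\subseteq s\cup A$.

\begin{Lem}\label{lem:mathias}
Let $U$ be a Ramsey ultrafilter in $V$.
\begin{enumerate}
\item For every $s$ and every statement $\varphi$, some $(s,A)$ decides $\varphi$.
\item An infinite set $x$ in an outer model is $\bM_U$--generic over $V$ iff
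$x\subseteq^*A$ for all $A\in U$.
\item If $x$ is generic and $(A_s:s\in[\omega]^{<\omega})\in V$ is a family of
sets in $U$, then $x\setminus s\subseteq A_s$ for almost all $s\sqsubseteq x$.
In particular, $n\mapsto x(n)$ is a dominating real.
\item If $\Vdash\dot f<g$ and $h$ is a width, then for every $s$ there are
$A\in U$ and an $h$--slalom $S$ such that $(s,A)\Vdash\dot f\in S$.
\end{enumerate}
\end{Lem}

\begin{proof}
Items 1 and 2 are due to Mathias \cite{Mathias}. The other two are well known
consequences.

For 3, note that $x$ is almost contained in a diagonal of the sets
$\bigcap_{s\subseteq k+1}A_s$.

For 4, let $(t,A_{t,i})$ force $\dot f(i)=f_t(i)$. Let $A\in U$ be a diagonal of
the sets $\bigcap\{A_{t,i}:t\subseteq k+1,\ i\leq k\}$, lying above $s$. Ramsey
ultrafilters are rapid, so we can assume that $2^{|A\cap i|+1}\leq h(i)$ whenever
$h(i)\geq2$. We can also assume $A\subseteq A_{s,i}$ for the finitely many $i$
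with $h(i)=1$; for these $i$, $(s,A)$ decides $\dot f(i)$. For any other $i$, let
$k=\min(A\setminus i)$. Then $(s,A)$ forces $\dot f(i)=f_{x\cap(k+1)}(i)$, which
leaves at most $2^{|A\cap i|+1}$ possible values.
\end{proof}

\section{Preservation and the Size of the Continuum}\label{sec:main}

Kellner and Shelah \cite{KS} prove preservation of ``old reals are not null''
for countable support iterations of suitably definable (nep) forcings. As they
point out, finite support cannot be used for this, since it adds Cohen reals at
limits. The same is true for the Laver property. Countable support has a price,
however: any $\omega_1$ consecutive nontrivial steps collapse the previous
continuum to $\aleph_1$. So long iterations of this kind give
$2^{\aleph_0}\leq\aleph_2$. How to get past $\aleph_2$ without Cohen reals is a
basic problem of the subject, see \cite{Sh666}.

The natural test case is BC. It fails if $\fb=\aleph_1$, and it fails if
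$\cov(\mathcal M)>\aleph_1$. So one has to add dominating reals and avoid Cohen
reals. BC holds in Laver's model \cite{Laver}, where the old reals are not null
\cite{JS}, and in the Mathias model \cite{Baumgartner}. Judah, Shelah and Woodin
\cite{JSW} obtained BC with large continuum by adding random reals to Laver's
model. This leaves $\fb=\fd=\aleph_2$. To our knowledge, no model of BC with
$\fd>\aleph_2$ was known, and no forcing with the Laver property that turns a
model of CH into a model of $\fb>\aleph_2$.

\begin{Thm}\label{thm:main}
Assume CH. Let $\kappa\geq\aleph_2$ be regular and
$\mu=\mu^{\aleph_0}\geq\kappa$. There are a $\sigma$--closed $\aleph_2$--cc
forcing $R$ and an $R$--name $\bP$ for a ccc forcing such that the extension $W$
by $R\ast\bP$ satisfies the following:
\begin{enumerate}
\item $W$ has the Laver property over $V$. In particular
$\cov(\mathcal M)=\cov(\mathcal N)=\aleph_1$.
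\item $\fb=\fs=\fd=\kappa$ and $2^{\aleph_0}=\mu$.
\item BC holds in $W$, and also after adding any number of random reals to $W$.
\end{enumerate}
\end{Thm}

So the only restrictions that BC puts on $\fb$ are the classical ones: $\fb$ is
regular and at least $\aleph_2$.

The forcing $\bP$ adds a tower of Mathias reals $x_\alpha$ for an increasing
sequence of Ramsey ultrafilters. (With finite support, such towers were used in
\cite{BlassShelah}.) There are two problems to solve.

The first is what to do at limits. On a countable set of coordinates we use
Magidor's iteration of Prikry type forcings \cite{Magidor,Gitik}: only finitely
many stems may be changed, but all the measure one sets may be shrunk. The
countable pieces are glued together along a coherent Suslin forest, a notion
studied in \cite{Jech,Eskew}. The forest is added by $R$. A $\sigma$--closed
forcing that prepares a ccc iteration was used for BC in \cite{GKSW}, with
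length $\omega_2$.

The second and main problem is where the Ramsey ultrafilters come from. After
$\omega_2$ steps we have $\cov(\mathcal M)=\aleph_1<2^{\aleph_0}$, so the usual
constructions are not available. And forcing with
$\mathcal P(\omega)/\mathrm{fin}$ would collapse the continuum; compare Brendle's
theorem that two successive Mathias reals force CH \cite{Brendle}. In section
\ref{sec:clock} we show that an ultrafilter can be generated by Borel functions
of a \emph{single} real, with the functions coded in $V$. There are only
$\aleph_1$ such functions, so $R$ can choose them in advance.

\section{Preservation in Short Iterations}\label{sec:short}

Let $v$ be a countable set of ordinals, and let $D$ be an $=^*$--class of
functions from $v$ to $[\omega]^{<\omega}$. So $D$ is countable. Its members are
called \emph{stems}.

\begin{Def}\label{def:short}
A \emph{short iteration} on $(v,D)$ consists of forcings $P_\alpha$ and, for
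$\xi\in v$, $P_\xi$--names $\dot U_\xi$ for Ramsey ultrafilters, such that:
\begin{enumerate}
\item $P_\alpha$ is the set of pairs $p=(t,\bar A)$, where $t$ is the restriction
of a stem to $v\cap\alpha$, $\bar A=(\dot A_\xi:\xi\in v\cap\alpha)$, and
$\dot A_\xi$ is a nice $P_\xi$--name for a member of $\dot U_\xi$. We write
$p(\xi)=(t(\xi),\dot A_\xi)$.
\item $q\leq p$ iff for all $\xi\in v\cap\alpha$, $q\res\xi$ forces
$q(\xi)\leq p(\xi)$ in $\bM_{\dot U_\xi}$.
\end{enumerate}
We write $P$ for $P_\alpha$ if $v\subseteq\alpha$. An \emph{$\alpha$--name} is a
$P_\alpha$--name.
\end{Def}

Finitely many conditions with the same stem have a common extension. So $P$ is
$\sigma$--centered, nice names for reals are countable, and
$|P|\leq2^{\aleph_0}$.

If $q\leq p\res\alpha$ in $P_\alpha$, then $q$ followed by the rest of $p$ is an
extension of $p$. So $B_\alpha:=\ro(P_\alpha)$ is a complete subalgebra of
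$B:=\ro(P)$, and for $b\in B_\alpha$ we have $p\leq b$ iff $p\res\alpha\leq b$.
For $\xi\in v$, $P_{\xi+1}$ is dense in $P_\xi\ast\bM_{\dot U_\xi}$. We call the
Mathias real $x_\xi$, and set $\bar x=(x_\xi:\xi\in v)$.

A \emph{promise} on an interval $I$ is a sequence
$\bar A=(\dot A_\xi:\xi\in v\cap I)$ of names as in \ref{def:short}(1). An
\emph{$\alpha$--promise} is a promise on $[\alpha,\infty)$. For a stem $t$ and a
promise $\bar A$ on $I$, set
\[
[t,\bar A]:=\bv{\,t(\xi)\sqsubseteq x_\xi\subseteq t(\xi)\cup\dot A_\xi
\text{ for all }\xi\in v\cap I\,}.
\]
We can intersect a family of promises coordinatewise, provided that each
coordinate is affected only finitely often. We can also mix $\alpha$--promises
along an antichain of $B_\alpha$.

\begin{Lem}\label{lem:basic}
\begin{enumerate}
\item A condition $(t,\bar A)\in P$ is equal to $[t,\bar A]$ in $B$. So if
$\bar A$ is an $\alpha$--promise and $0\neq b\in B_\alpha$, then
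$b\wedge[t,\bar A]\neq0$.
\item If $\bar A^t$ is a promise for each $t\in D$, then
$\bigvee_{t\in D}[t,\bar A^t]=1$.
\item For every stem $d$ and promise $\bar A$ on $I$, it is forced that
$d(\xi)\sqsubseteq x_\xi\subseteq d(\xi)\cup\dot A_\xi$ for almost all
$\xi\in v\cap I$.
\end{enumerate}
\end{Lem}

\begin{proof}
1. Clearly $(t,\bar A)\leq[t,\bar A]$. Let $q=(t',\bar A')\leq[t,\bar A]$. Since
$t'=^*t$, we can assume, after strengthening $q$ finitely often, that
$t(\xi)\sqsubseteq t'(\xi)$ for all $\xi$. Now $q$ forces
$t'(\xi)\setminus t(\xi)\subseteq\dot A_\xi$, hence so does $q\res\xi$. Therefore
$(t',\bar A'\cap\bar A)$ extends both $q$ and $(t,\bar A)$.

2. Every $(t,\bar A')$ has the extension
$(t,\bar A'\cap\bar A^t)\leq[t,\bar A^t]$.

3. Apply 2 with $\bar A^t=\bar A$, and use $t=^*d$.
\end{proof}

By item 1, the generic filter can be recovered from $\bar x$ by recursion on
$\alpha$. So we will speak of generic sequences.

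The next lemma is the Prikry property. The proof follows the usual one for
Magidor iterations.

\begin{Lem}\label{lem:pure}
Let $t$ be a stem and $\alpha$ an ordinal.
\begin{enumerate}
\item For $b\in B$ there are $b^*\in B_\alpha$ and an $\alpha$--promise $\bar A$
with $[t,\bar A]\leq(b\leftrightarrow b^*)$.
\item If $\Vdash\dot a<\dot m<\omega$ and $\dot m$ is an $\alpha$--name, then
there are an $\alpha$--name $\dot a^*<\dot m$ and an $\alpha$--promise $\bar A$
with $[t,\bar A]\leq\bv{\dot a=\dot a^*}$.
\end{enumerate}
\end{Lem}

\begin{proof}
To get 2 from 1, apply 1 to each $\bv{\dot a=j}$ and intersect the promises for
$j<\dot m$.

We prove 1 by induction on the order type of $v$. We can assume
$v\not\subseteq\alpha$. If $v$ has a maximum $\beta$, apply
\ref{lem:mathias}(1) in the $P_\beta$--extension, and then the induction
hypothesis to the resulting element of $B_\beta$.

Otherwise let $\alpha=\alpha_0<\alpha_1<\dots$ converge to $\sup v$. Call
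$e\in B_{\alpha_n}$ \emph{$n$--decisive} if there are $c\in B_{\alpha_n}$ and an
$\alpha_n$--promise $\bar A$ with $e\wedge[t,\bar A]\leq(b\leftrightarrow c)$. By
mixing, there is a largest $n$--decisive element $e_n$, say with witnesses $c_n$
and $\bar A^n$. We have to show $e_0=1$.

The induction hypothesis for $P_{\alpha_{n+1}}$ gives $e',c'\in B_{\alpha_n}$ and
a promise $\bar E^n$ on $[\alpha_n,\alpha_{n+1})$ such that
\[
[t,\bar E^n]\leq(e_{n+1}\leftrightarrow e')\wedge(c_{n+1}\leftrightarrow c').
\]
Then $c'$ and $\bar E^n\cup\bar A^{n+1}$ witness that $e'$ is $n$--decisive. So
$[t,\bar E^n]\wedge e_{n+1}\leq e_n$.

If $e_0\neq1$, there is a condition $q\leq\neg e_0\wedge[t,\bigcup_n\bar E^n]$
that decides $b$. Then $q\leq\neg e_n$ for all $n$. But the stem of $q$ agrees
with $t$ from some $\alpha_n$ on. So $q\res\alpha_n$ is $n$--decisive, a
contradiction.
\end{proof}

\begin{Thm}\label{thm:laver}
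Let $t$ be a stem, $h$ a width, $\dot g$ an $\alpha$--name for a member of
$\omega^\omega$, and $\Vdash\dot f<\dot g$. Then there are an $\alpha$--name
$\dot S$ for an $h$--slalom and an $\alpha$--promise $\bar A$ with
$[t,\bar A]\leq\bv{\dot f\in\dot S}$.

So by \ref{lem:basic}(2), it is forced that $\dot f$ belongs to an $h$--slalom of
$V[\bar x\res\alpha]$.
\end{Thm}

\begin{proof}
We use induction on the order type of $v$, and assume $v\not\subseteq\alpha$.
Let $h'=\lfloor h^{1/3}\rfloor$. All slaloms below have their $i$--th set
contained in $\dot g(i)$. A slalom of this kind is coded by a function below
$2^{\dot g}$. So the induction hypothesis also applies to names for
$h'$--slaloms, and covers them by $(h')^2$--slaloms.

If $v$ has a maximum $\beta$, use \ref{lem:mathias}(4) to cover $\dot f$ by an
$h'$--slalom that has a $\beta$--name. Then apply the induction hypothesis to
this name.

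Otherwise let $\alpha=\alpha_0<\alpha_1<\dots$ converge to $\sup v$. By
\ref{lem:pure}(2) there are $\alpha_n$--names $\dot f_n<\dot g$ and
$\alpha_n$--promises $\bar A^{n,i}$ with
\[
[t,\bar A^{n,i}]\leq\bv{\dot f(i)=\dot f_n(i)}.
\]
By the induction hypothesis there are $\alpha_n$--names $\dot T_n$ for
$h'$--slaloms and promises $\bar E^n$ on $[\alpha_n,\alpha_{n+1})$ with
\[
[t,\bar E^n]\leq\bv{\dot f_{n+1}\in\dot T_n}.
\]
Now apply the induction hypothesis to each $\dot T_n$ and each stem of
$P_{\alpha_n}$. By \ref{lem:basic}(2), this gives $\alpha$--names $\dot S^j$
($j\in\omega$) for $(h')^2$--slaloms such that it is forced that every
$\dot T_n$ is contained in some $\dot S^j$. We can assume
$\dot S^0(i)=\{\dot f_0(i)\}$. Set
\[
\dot S(i):=\bigcup_{j<h'(i)}\dot S^j(i).
\]
This is an $\alpha$--name for an $h$--slalom. There are $\alpha_n$--names
$\dot m_n$ for natural numbers, forced to be increasing in $n$, such that
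$\dot T_n(i)\subseteq\dot S(i)$ for all $i\geq\dot m_n$.

Let $\bar A$ be the intersection of all $\bar E^n$ and all $\bar A^{n,i}$ with
$i<\dot m_n$. This is an $\alpha$--promise: a coordinate $\xi$ is affected only by
the finitely many $n$ with $\alpha_n\leq\xi$, and for these $\dot m_n$ is a
$\xi$--name.

Assume that $[t,\bar A]$ is in the generic filter. Then $f\res m_n=f_n\res m_n$
for all $n$. We have $f_0\in S$. If $f_n\in S$, then $f_{n+1}\in S$, because
$f_{n+1}(i)=f_n(i)$ for $i<m_n$, and $f_{n+1}(i)\in T_n(i)\subseteq S(i)$ for
$i\geq m_n$. So all $f_n$ are in $S$, and hence so is $f$.
\end{proof}

When is a subsequence of $\bar x$ generic? It is enough that the ultrafilters
cohere:

\begin{Lem}\label{lem:restrict}
Let $u\subseteq v$. Let $P$ be a short iteration on $(v,D)$, and let $P'$ be one
on $(u,\{t\res u:t\in D\})$, with ultrafilters $\dot U'_\xi$. Assume for every
$\xi\in u$: if $P$ forces that $\bar x\res(u\cap\xi)$ is $P'_\xi$--generic, then
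$P$ forces $\dot U'_\xi\subseteq\dot U_\xi$.

Then $P$ forces that $\bar x\res u$ is $P'$--generic, and this induces a complete
embedding of $B'=\ro(P')$ into $B$.
\end{Lem}

\begin{proof}
We use induction on the order type of $u$. So for $\xi\in u$, $B'_\xi$ is a
complete subalgebra of $B_\xi$, and promises for $P'$ can be read as promises for
$P$ (with $\omega$ at the coordinates outside $u$). Hence for every
$(t,\bar A)\in P'$, some condition of $P$ forces the statement defining
$[t,\bar A]$. So the induced homomorphism will be injective, and we only have to
prove genericity. If $u$ has a maximum, it follows from \ref{lem:mathias}(2).

Otherwise let $0=\alpha_0<\alpha_1<\dots$ converge to $\sup u$. In the
$P$--extension, let $G'$ be the set of $r\in P'$ such that each $r\res\alpha_n$
is in the generic filter given by $\bar x\res(u\cap\alpha_n)$. Then $G'$ is
upwards closed. Any two of its members are compatible, since their stems agree
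from some $\alpha_n$ on. It remains to show that $G'$ meets a given dense set
$\mathcal D\subseteq P'$.

Let $p\in P$ have stem $t$. Let $c_n$ be the least element of $B'_{\alpha_n}$
above $p\res\alpha_n$; so $c_0=1$. By \ref{lem:pure}(1) for
$P'_{\alpha_{n+1}}$, there are $c^*\in B'_{\alpha_n}$ and a $P'$--promise
$\bar E^n$ on $[\alpha_n,\alpha_{n+1})$ with
$[t\res u,\bar E^n]\leq(c_{n+1}\leftrightarrow c^*)$. Intersecting the promise of
$p$ with $\bar E^n$ gives a condition below $c^*$ whose restriction to $\alpha_n$
is still $p\res\alpha_n$. So $c_n\leq c^*$, and therefore
\[
c_n\wedge[t\res u,\bar E^n]\leq c_{n+1}.
\]
Thus the condition $(t\res u,\bigcup_n\bar E^n)$ of $P'$ is below every $c_n$.
Extend it to some $r\in\mathcal D$. The stem of $r$ agrees with $t$ from some
$\alpha_n$ on. Since $r\res\alpha_n\leq c_n$, some $q\in P_{\alpha_n}$ is below
both $r\res\alpha_n$ and $p\res\alpha_n$. Continue $q$ from $\alpha_n$ on with the
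stem $t$ and the intersection of the promises of $p$ and $r$. This extends $p$
and forces $r\in G'$.
\end{proof}

\section{Ramsey Ultrafilters from a Single Real}\label{sec:clock}

Let $\cZ$ be the set of Borel maps $Z:[\omega]^\omega\to[\omega]^\omega$ such that
$Z(y)\subseteq y$ for all $y$. Set $Z'\leq Z$ if $Z'(y)\subseteq^*Z(y)$ for all
$y$. These statements are $\Pi^1_1$ in the codes, so they remain true in
extensions.

The forcing $\cZ$ has size $2^{\aleph_0}$. It is $\sigma$--closed: given a
decreasing sequence $(Z_n)$, let the $n$--th element of $Z(y)$ be the least member
of $\bigcap_{i\leq n}Z_i(y)$ above the previous elements.

\begin{Def}\label{def:clock}
Let $B$ be a complete Boolean algebra with generic filter $G$. A name $\dot y$ for
an infinite subset of $\omega$ is a \emph{clock} for $B$ if there are filters
$F_k$ on $B$ ($k\in\omega$) such that:
\begin{enumerate}
\item each quotient $B/F_k$ is finite;
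\item for every sequence of elements $b_k\in F_k$, it is forced that $b_k\in G$
for almost all $k\in\dot y$.
\end{enumerate}
\end{Def}

For example, by \ref{lem:mathias}(1,3) a Mathias real is a clock for its own
forcing. But a clock does not have to generate the extension. Nevertheless, it
provides homogeneous sets for all reals of the extension:

\begin{Thm}\label{thm:clock}
Let $\dot y$ be a clock for $B$, let $\dot X_j$ ($j\in\omega$) be names for subsets
of $\omega$, and let $Z_0\in\cZ$. Then there is a $Z\leq Z_0$ such that $B$ forces:
\begin{itemize}
\item[$(\ast)$] For almost all $k\in Z(\dot y)$ and all $j\leq k$, the set
$Z(\dot y)\setminus(k+1)$ is contained in $\dot X_j$ or disjoint from $\dot X_j$.
\end{itemize}
\end{Thm}

\begin{proof}
A \emph{selector} is a Borel map $\Phi:[\omega]^\omega\to\omega$ with
$\Phi(y)\in Z_0(y)$ for all $y$. We order selectors pointwise. The maximum of two
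selectors is a selector. For finite $s$, let
$N_s=\{y\in[\omega]^\omega:s\sqsubseteq y\}$.

For nonempty $s$ with maximum $k$, the \emph{$s$--type} of $\Phi$ is the sequence
\[
\bigl(\,\bv{s\sqsubseteq\dot y\ \&\ \Phi(\dot y)\in\dot X_j}/F_k\ :\ j\leq k\,\bigr).
\]
It depends only on $\Phi\res N_s$, and there are only finitely many $s$--types.
Call an $s$--type \emph{recurrent} if above every selector there is a selector of
this type. For each non--recurrent type choose a selector witnessing this, and let
$\Theta_s$ be a selector above all of these, with values above $\max s$. So any
selector that is above $\Theta_s$ on $N_s$ has a recurrent $s$--type.

For every finite $s$ (including $\emptyset$), the sets $N_{s\cup\{k\}}$ with $k$
above $s$ are pairwise disjoint. So there is a selector $\Theta^+_s$ that agrees
with $\Theta_{s\cup\{k\}}$ on $N_{s\cup\{k\}}$ for each such $k$.

We choose selectors $\Psi_s\geq\Theta^+_s$ by induction on $|s|$. Set
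$\Psi_\emptyset=\Theta^+_\emptyset$. Let $s'=s\cup\{k\}$ with $k$ above $s$. On
$N_{s'}$ we have $\Psi_s\geq\Theta_{s'}$, so the $s'$--type of $\Psi_s$ is
recurrent. Let $\Psi_{s'}\geq\Theta^+_{s'}$ have the same $s'$--type as $\Psi_s$.

Let $b_k$ be the Boolean value of the statement
\begin{quote}
if $k\in\dot y$, then for all $j\leq k$:\quad
$\Psi_{\dot y\cap k}(\dot y)\in\dot X_j$ iff
$\Psi_{\dot y\cap(k+1)}(\dot y)\in\dot X_j$.
\end{quote}
There are only finitely many $s'$ with maximum $k$, so the equality of types gives
$b_k\in F_k$.

For $k\in y$, set $z(y,k):=\Psi_{y\cap(k+1)}(y)$. This is a member of
$Z_0(y)\subseteq y$ above $k$. Define $Z(y)=\{l_0,l_1,\dots\}$ by
$l_0=\min Z_0(y)$ and $l_{n+1}=z(y,l_n)$. Then $Z$ is Borel and $Z\leq Z_0$.

Work in the extension. Since $y$ is a clock, there is a $k_0$ such that
$b_k\in G$ for all $k\in y\setminus k_0$. Let $k_0\leq k\leq k'$ be in $y$, and
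$j\leq k$. Passing from $k$ to $k'$ through consecutive elements of $y$, we see
that $z(y,k)\in X_j$ iff $z(y,k')\in X_j$. So if $l_n\geq k_0$ and $j\leq l_n$,
then either all or none of $l_{n+1},l_{n+2},\dots$ are in $X_j$.
\end{proof}

\begin{Cor}\label{cor:ramsey}
Let $Q$ be a $\sigma$--centered forcing and $\dot y$ a $Q$--name, both in a model
$V'$. Let $H$ be $\cZ$--generic over $V'$, and assume that in $V'[H]$, $\dot y$ is
a clock for $\ro(Q)$. Then in $V'[H]$, $Q$ forces that
\[
U=\{A\subseteq\omega:\ Z(\dot y)\subseteq^*A\text{ for some }Z\in H\}
\]
is a Ramsey ultrafilter.
\end{Cor}

\begin{proof}
Clearly $U$ is a proper filter containing the cofinite sets. Let $(\dot X_j)$ be a
sequence of nice names in $V'[H]$. As $Q$ is ccc in $V'[H]$ and $\cZ$ is
$\sigma$--closed, the sequence is in $V'$. Whether $Q$ forces $(\ast)$ for a given
$Z$ is absolute between $V'$ and $V'[H]$. So the set of these $Z$ is in $V'$. It is
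dense by the theorem, so it contains some $Z\in H$.

For a constant sequence, $(\ast)$ shows that $U$ contains $X_0$ or its complement.
If all $X_k$ are in $U$, then no tail of $Z(y)$ is disjoint from $X_k$. So by
$(\ast)$, some tail of $Z(y)$ is a diagonal of $(X_k)$.
\end{proof}

\section{The Long Iteration}\label{sec:long}

We now construct $R\ast\bP$ and prove items 1 and 2 of Theorem \ref{thm:main}.
Assume CH, and let $\lambda$ be the ordinal sum $\mu+\kappa$. So $|\lambda|=\mu$,
and $\lambda$ has cofinality $\kappa$.

\subsection*{The Preparation}

For each $\delta<\lambda$ of cofinality $\omega$, fix a cofinal
$C^0_\delta\subseteq\delta$ of order type $\omega$. Let
$R=R_0\times R_1\times R_2$, where:
\begin{itemize}
\item $R_0$ consists of the countable partial functions from $\lambda$ to
$[\omega]^{<\omega}$, with $t'\leq t$ iff $\dom t\subseteq\dom t'$ and
$t'\res\dom t=^*t$;
\item $R_1$ consists of the countable partial functions from $\lambda$ to
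$\omega$, ordered by extension;
\item $R_2$ is the countable support product of $\lambda$ copies of $\cZ$.
\end{itemize}
$R$ is $\sigma$--closed. (A decreasing sequence in $R_0$ becomes
$\subseteq$--increasing after finitely many changes in each term.) By CH and the
$\Delta$--system lemma, $R$ is $\aleph_2$--cc. So the extension $V_1$ by $R$ has
the same cofinalities and countable sequences of ordinals as $V$.

Let $\bT$ be the generic filter on $R_0$, let $e:\lambda\to\omega$ be added by
$R_1$, and let $H_\gamma\subseteq\cZ$ ($\gamma<\lambda$) be added by $R_2$. Let
$C_\delta$ be $C^0_\delta$ without its first $e(\delta)$ elements.

For countable $v\subseteq\lambda$, the set $D^v=\{t\in\bT:\dom t=v\}$ is one
$=^*$--class, and $D^u=\{t\res u:t\in D^v\}$ for $u\subseteq v$. Two functions
\emph{agree} if they are equal on their common domain. The union of two members of
$\bT$ that agree is in $\bT$.

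A \emph{limit point} of $v$ is an ordinal $\delta>0$ with
$\sup(v\cap\delta)=\delta$. Call a countable $v\subseteq\lambda$ \emph{good} if
$C_\delta\subseteq v$ for all limit points $\delta$ of $v$. Initial segments of
good sets are good, and so is the union of a good set with a finite set.

\begin{Lem}\label{lem:prep}
In $V_1$:
\begin{enumerate}
\item Among any uncountably many members of $\bT$, there are two that agree.
\item Every countable subset of $\lambda$ is contained in a good set.
\end{enumerate}
\end{Lem}

\begin{proof}
1. This is the usual sealing argument. Let $\rho_0\in R$ force that
$\dot{\mathcal A}$ is a maximal family of members of $\bT$ no two of which agree.
For a finite function $\pi$ with $\dom\pi\subseteq\dom t$, let $t^\pi$ be $t$
overwritten by $\pi$.

We construct $\rho_0\geq\rho_1\geq\dots$ with first components
$t_0\subseteq t_1\subseteq\dots$. By bookkeeping, every finite function $\pi$ from
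$\bigcup_n\dom t_n$ to $[\omega]^{<\omega}$ is treated at some step $n$ with
$\dom\pi\subseteq\dom t_n$, as follows. Since $\rho_n$ forces $t_n^\pi\in\bT$,
there are $\rho_{n+1}\leq\rho_n$ and a function $a_\pi$ agreeing with $t_n^\pi$
such that $\rho_{n+1}\Vdash a_\pi\in\dot{\mathcal A}$. We can assume
$t_{n+1}\leq a_\pi$ in $R_0$. After changing finitely many values, $t_{n+1}$
extends $t_n$ and agrees with $a_\pi$ outside $\dom t_n$. So
$a_\pi\subseteq t_{n+1}^\pi$.

Let $\rho_\omega$ be a lower bound with first component $t_\omega=\bigcup_nt_n$.
It forces that each $a\in\dot{\mathcal A}$ agrees with some $t_\omega^\pi$, hence
with $a_\pi$, hence is equal to $a_\pi$. So $\dot{\mathcal A}$ is forced to be
countable.

2. We first show in $V$: every countable $a\subseteq\lambda$ is contained in a
countable $v$ such that $C^0_\delta\subseteq^*v$ for all limit points $\delta$ of
$v$.

List the limit points of $a$ as $\delta_0,\delta_1,\dots$, and the closure of $a$
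as $\beta_0,\beta_1,\dots$. (Both sets are at most countable.) Let $K_i$ be a
nonempty final segment of $C^0_{\delta_i}$ that lies above all $\beta_j<\delta_i$
with $j\leq i$. Set $v=a\cup\bigcup_iK_i$. It is enough to see that $v$ has no new
limit points.

Assume $\varepsilon$ is one. Pick $\varepsilon_0<\varepsilon$ above
$a\cap\varepsilon$, and let $\beta_j=\min(a\setminus\varepsilon)$. Then $a$ has no
limit point in $(\varepsilon_0,\beta_j]$. So if $K_i$ meets
$(\varepsilon_0,\varepsilon)$, then $\delta_i>\beta_j$. This implies that $i<j$
and that $K_i\cap\varepsilon$ is finite. So $v\cap(\varepsilon_0,\varepsilon)$ is
finite, a contradiction.

Now let $e_0\in R_1$ and a countable $a$ be given. We can assume that $a$ contains
$C^0_\delta$ for all $\delta\in\dom e_0$ of cofinality $\omega$. Take $v$ as
above, and extend $e_0$ by large enough values at the remaining limit points of
$v$. This forces $v$ to be good.
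\end{proof}

\subsection*{The Countable Pieces}

We work in $V_1$. For a good set $v$, let $\gamma(v)$ be the least ordinal
$\gamma$ with $v\subseteq\gamma$. It is $0$, a successor, or of cofinality
$\omega$. For each such $\gamma$ we define a set $y_\gamma\subseteq\omega$ from the
Mathias reals:
\begin{itemize}
\item $y_0=\omega$ and $y_{\beta+1}=x_\beta$.
\item If $\gamma$ has cofinality $\omega$, let $\gamma_0<\gamma_1<\dots$ enumerate
$C_\gamma$, and fix a stem $d_\gamma\in D^{C_\gamma}$. (These stems are chosen once
and for all, in $V[\bT,e]$.) Set
\[
k^\gamma_n=\min\bigl(x_{\gamma_n}\setminus d_\gamma(\gamma_n)\bigr),\qquad
y_\gamma=\{k^\gamma_n:n\in\omega\}.
\]
\end{itemize}
If $v$ is good, then $y_{\gamma(v)}$ depends only on $\bar x\res v$. In any short
iteration on $(v,D^v)$ it is infinite: in the limit case, \ref{lem:basic}(3) gives
$k^\gamma_n\geq n$ for almost all $n$. Let $\dot U^v$ name the filter
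\[
\{A\subseteq\omega:\ A\in V_1[\bar x\res v],\
Z(y_{\gamma(v)})\subseteq^*A\text{ for some }Z\in H_{\gamma(v)}\}.
\]
Note that $y_{\gamma(v)}\in U^v$.

\begin{Thm}\label{thm:pieces}
For every good $v$ there is a short iteration $P^v$ on $(v,D^v)$ which uses the
ultrafilter $\dot U^{v\cap\xi}$ at each $\xi\in v$. Moreover:
\begin{enumerate}
\item $\dot y_{\gamma(v)}$ is a clock for $B^v:=\ro(P^v)$.
\item $P^v$ forces that $\dot U^v$ is a Ramsey ultrafilter.
\item If $u\subseteq v$ is good, then restriction of $\bar x$ to $u$ induces a
complete embedding of $B^u$ into $B^v$, and $P^v$ forces
$\dot U^u\subseteq\dot U^v$.
\end{enumerate}
\end{Thm}

\begin{proof}
We use induction on $\gamma=\gamma(v)$. For $\xi\in v$ we have
$\gamma(v\cap\xi)<\gamma$. So by item 2 for these sets, $P^v$ is well defined, and
$P^v_\xi=P^{v\cap\xi}$. We carry one more statement through the induction:
\begin{itemize}
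\item[$(\dagger)$] Let $d\in D^v$, and let $\bar A^k$ ($k\in\omega$) be
$0$--promises. Say that $k$ is \emph{safe at $\xi$} if
\[
x_\xi\setminus\bigl(d(\xi)\cup(k+1)\bigr)\subseteq A^k_\xi.
\]
Then it is forced that almost all $k\in y_\gamma$ are safe at every $\xi\in v$.
\end{itemize}

\emph{Proof of $(\dagger)$.} For $\gamma=0$ there is nothing to do. Let
$\xi\in v$. The set of those $k$ that are safe at all members of $v\cap\xi$ has a
$\xi$--name. By $(\dagger)$ for $v\cap\xi$, it is in $U^{v\cap\xi}$. Let
$\dot E_\xi$ be a $\xi$--name for a subset of it which is in $U^{v\cap\xi}$ and is a
diagonal of $(A^k_\xi:k\in\omega)$.

If $\gamma=\beta+1$, then $x_\beta\subseteq^*E_\beta$. So almost all
$k\in x_\beta$ are safe below $\beta$, and also at $\beta$.

Let $\gamma$ be a limit. For each $\xi\in v$ there are only finitely many $n$ with
$\gamma_n<\xi$, and for these $k^\gamma_n$ has a $\xi$--name. So we can shrink
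$\dot E_\xi$ to get
\[
E_\xi\subseteq A_\xi^{k^\gamma_n}\quad\text{whenever }\gamma_n<\xi.
\]
In the extension, by \ref{lem:basic}(3), every large enough $n$ satisfies
$d(\gamma_n)=d_\gamma(\gamma_n)$ and $x_\xi\setminus d(\xi)\subseteq E_\xi$ for all
$\xi\in v\setminus\gamma_n$. For such $n$, $k=k^\gamma_n$ is in $E_{\gamma_n}$. So
$k$ is safe below $\gamma_n$. It is safe at $\gamma_n$ since $E_{\gamma_n}$ is a
diagonal. It is safe above $\gamma_n$ by the displayed inclusion.

\emph{Proof of 1.} Fix $d\in D^v$ and an injection $\iota:v\to\omega$. Let $D_k$ be
the finite set of stems $t$ such that $t(\xi)=d(\xi)$ if $\iota(\xi)\geq k$, and
$t(\xi)\subseteq d(\xi)\cup(k+1)$ if $\iota(\xi)<k$. For each stem $t$, the set
\[
\{b\in B^v:\ (t,\bar A)\leq b\text{ for some }\bar A\}
\]
is an ultrafilter, by \ref{lem:pure}(1) with $\alpha=0$. Let $F_k$ be the
intersection of these ultrafilters for $t\in D_k$. Then $B^v/F_k$ is finite.

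Let $b_k\in F_k$ for all $k$. Choose $0$--promises $\bar A^k$, decreasing in $k$ at
every coordinate, such that $(t,\bar A^k)\leq b_k$ for all $t\in D_k$. Work in the
extension. By \ref{lem:basic}(3), almost all $\xi\in v$ satisfy
\[
d(\xi)\sqsubseteq x_\xi\subseteq d(\xi)\cup A_\xi^{\iota(\xi)}.
\]
Let $k$ be safe at all coordinates, and so large that each exceptional $\xi$ has
$\iota(\xi)<k$ and $d(\xi)\subseteq k+1$. By $(\dagger)$, almost all
$k\in y_\gamma$ are like this. Set
\[
t(\xi)=\begin{cases}
x_\xi\cap\bigl(d(\xi)\cup(k+1)\bigr)&\text{if }\iota(\xi)<k,\\
d(\xi)&\text{otherwise.}
\end{cases}
\]
Then $t\in D_k$, and $t(\xi)\sqsubseteq x_\xi$ for all $\xi$. Also
$x_\xi\setminus t(\xi)\subseteq A^k_\xi$: in the first case because $k$ is safe, in
the second because $A^{\iota(\xi)}_\xi\subseteq A^k_\xi$. So by
\ref{lem:basic}(1), $(t,\bar A^k)$ is in the generic filter, and so is $b_k$.

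\emph{Proof of 2.} Let $V'=V[\bT,e,(H_\eta:\eta\neq\gamma)]$. Then $H_\gamma$ is
$\cZ$--generic over $V'$, and $V_1=V'[H_\gamma]$. The conditions and nice names of
$P^v$ are built from ordinals by forming countable sets, so they are in $V$.
Whether a $\xi$--name is forced to be in $\dot U^{v\cap\xi}$ is determined by
$P^v_\xi$, $\dot y_\eta$ and $H_\eta$, where $\eta=\gamma(v\cap\xi)<\gamma$. So by
induction on $\xi$, $V'$ computes the same $P^v$ as $V_1$. Now use item 1 and
Corollary \ref{cor:ramsey}.

\emph{Proof of 3.} For $\xi\in u$ we have $U^{u\cap\xi}\subseteq U^{v\cap\xi}$ by
induction. So Lemma \ref{lem:restrict} gives the embedding. If $\gamma(u)=\gamma$,
then $U^u$ and $U^v$ have the same generators.

Otherwise let $\dot A$ be a $P^u$--name for a member of $\dot U^u$. It is enough to
show $y_\gamma\subseteq^*A$. If $\gamma=\beta+1$, then $u\subseteq v\cap\beta$. So
$A\in U^{v\cap\beta}$ by induction, and $x_\beta\subseteq^*A$. If $\gamma$ is a
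limit, then in the same way $A\in U^{v\cap\gamma_n}$ whenever
$\gamma_n\geq\gamma(u)$. By \ref{lem:basic}(3), $k^\gamma_n\in A$ for almost all
$n$.
\end{proof}

\subsection*{The Limit}

By \ref{lem:prep}(2), the good sets are $\sigma$--directed. The embeddings of
\ref{thm:pieces}(3) commute, since they are induced by restriction. Let $\bP$ be
the set of nonzero elements of the direct limit of the algebras $B^v$. A maximal
antichain of $B^v$ stays maximal in all larger $B^w$, and hence in $\bP$. So $\bP$
adds a sequence $\bar x=(x_\alpha:\alpha<\lambda)$ such that $\bar x\res v$ is
$P^v$--generic over $V_1$ for every good $v$. Let $W$ be the extension of $V_1$ by
$\bP$.

\begin{Lem}\label{lem:ccc}
$\bP$ is ccc, and every real of $W$ is in $V_1[\bar x\res v]$ for some good $v$.
\end{Lem}

\begin{proof}
Let $(t_i,\bar A^i)\in P^{v_i}$ for $i<\omega_1$. By \ref{lem:prep}(1), there are
$i\neq j$ such that $t_i$ and $t_j$ agree. Choose a good $w\supseteq v_i\cup v_j$
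and $t\in D^w$ extending $t_i\cup t_j$. By \ref{thm:pieces}(3), $\bar A^i$ and
$\bar A^j$ can be read as promises for $P^w$. Then $(t,\bar A^i\cap\bar A^j)$ is a
common extension.

So a nice name for a real involves only countably many members of $\bP$, and these
lie in one $B^v$.
\end{proof}

Say that a real appears \emph{before $\alpha$} if it is in $V_1[\bar x\res v]$ for
some good $v\subseteq\alpha$. In this case $v\cup\{\alpha\}$ is good, so $x_\alpha$
is $\bM_{U^v}$--generic over $V_1[\bar x\res v]$. Any fewer than $\kappa$ reals of
$W$ appear before a common $\alpha<\lambda$.

\begin{proof}[Proof of Theorem \ref{thm:main}(1,2)]
$V$ and $V_1$ have the same reals. So the Laver property follows from Lemma
\ref{lem:ccc} and Theorem \ref{thm:laver} with $\alpha=0$. Hence the $\aleph_1$
many meager (or null) Borel sets coded in $V$ cover the reals of $W$.

The enumeration of $x_\alpha$ dominates all functions that appear before $\alpha$,
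and $x_\alpha$ is not split by any set that appears before $\alpha$. So
$\fb,\fs\geq\kappa$ and $\fd\leq\kappa$. Since $\fb,\fs\leq\fd$, all three are
equal to $\kappa$.

There are $\mu$ many good sets, each $V_1[\bar x\res v]$ satisfies CH, and the
$x_\alpha$ are distinct. So $2^{\aleph_0}=\mu$.
\end{proof}

Note:\\
We could not have used the finite modifications of a single function $d$ on
$\lambda$ as stems. By \ref{lem:basic}(3), the map
$\xi\mapsto\min(x_\xi\setminus d(\xi))$ would be finite--to--one on every ordinal
below $\omega_1^V$, so $\omega_1$ would be collapsed. This is the reason for $\bT$.

\section{The Borel Conjecture and Preservation of Non--null}\label{sec:BC}

It remains to prove item 3 of Theorem \ref{thm:main}. We adapt the arguments of
\cite{Laver,Baumgartner} and, for the random reals, of \cite{JSW}. The following
lemma covers both cases.

\begin{Lem}\label{lem:BC}
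Work in $W$. Let $\alpha<\lambda$, let $Y$ be a compact metric space coded in $V$,
and let $(w_n:n\in\omega)$ be a sequence in $Y$. Then there is a countable
$C\subseteq Y$ with the following property:

Assume $(O_{n,j}:n,j\in\omega)$ is a family of open sets whose code appears before
$\alpha$, such that $O_{n,j}\subseteq O_{n,j+1}$ and $C\subseteq\bigcup_jO_{n,j}$
for all $n$. Then $w_n\in O_{n,x_\alpha(n)}$ for almost all $n$.
\end{Lem}

\begin{proof}
Using a continuous surjection from $2^\omega$ onto $Y$ coded in $V$, we can assume
$Y=2^\omega$. Write $x=x_\alpha$, and let $s_n$ consist of the first $n$ elements
of $x$. Choose a good $v\ni\alpha$ with $(w_n)\in V_1[\bar x\res v]$. Set
$M=V_1[\bar x\res(v\cap\alpha)]$ and $U=U^{v\cap\alpha}$.

Apply Theorem \ref{thm:laver} to $P^v$, the ordinal $\alpha+1$ and the width
$n\mapsto n+1$. We get a family $(\tau_{n,i}:i\leq n<\omega)\in M[x]$ with
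$\tau_{n,i}\in2^{x(n)}$ such that each $w_n\res x(n)$ is one of the $\tau_{n,i}$.
Fix in $M$ names $\dot\tau_{n,i}$ that are forced to have length $\dot x(n)$.

Work in $M$. For $|s|=n$ and $k$ above $s$, \ref{lem:mathias}(1) gives a condition
with stem $s\cup\{k\}$ that decides $\dot\tau_{n,i}$ for all $i\leq n$, say as
$\tau(s,k,i)\in2^k$. Let $c_{s,i}\in2^\omega$ be the limit of $\tau(s,k,i)$ as $k$
tends to $U$. Let $C$ be the set of all $c_{s,i}$. By \ref{lem:mathias}(3), for
almost all $n$ we have
\[
\tau_{n,i}=\tau(s_n,x(n),i)\quad\text{for all }i\leq n.
\]

Now let $(O_{n,j})$ be as in the lemma. It is coded in $M'=V_1[\bar x\res v']$ for
some good $v'$ with $v\cap\alpha\subseteq v'\subseteq\alpha$. For $|s|=n$, let
$l(s)$ be the least $l$ such that for all $i\leq n$, the basic open set given by
$c_{s,i}\res l$ is contained in $O_{n,l}$. The sets
\[
A_s=\{k\geq l(s):\ k\text{ is above }s,\text{ and }
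\tau(s,k,i)\res l(s)=c_{s,i}\res l(s)\text{ for all }i\leq n\}
\]
are in $U\subseteq U^{v'}$, and the family $(A_s)$ is in $M'$. Since $x$ is generic
over $M'$, \ref{lem:mathias}(3) gives $x(n)\in A_{s_n}$ for almost all $n$. So
$w_n\in O_{n,l(s_n)}\subseteq O_{n,x(n)}$ for almost all $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Let $\theta$ be any cardinal; the case $\theta=0$ is BC in $W$ itself. Assume
towards a contradiction that in $W$, some $b\in\bB_\theta$ forces that
$\{\dot z_\xi:\xi<\omega_1\}$ is an uncountable strong measure zero set. We can
assume that the names are given by Baire measurable maps
$z_\xi:2^\theta\to2^\omega$, any two of which differ almost everywhere.

Every countable subset of $\theta$ in $W$ is contained in a countable set of $V$.
So each $z_\xi$ is coded by a countable support in $V$ and a real. Since
$\kappa\geq\aleph_2$, all these reals appear before some $\alpha$. Set
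$x=x_\alpha$.

Let $\sigma_n:2^\theta\to2^{x(n)}$ be Baire measurable maps such that $b$ forces
that each $\dot z_\xi$ extends infinitely many $\dot\sigma_n$. Let $a\in V$ be a
countable subset of $\theta$ such that all $\sigma_n(r)$ depend only on $r\res a$.

Let $Y$ be the space of Borel probability measures on $2^a\times2^\omega$ with
first marginal $\Leb$. In the weak topology, $Y$ is compact and metrizable. Let
$\nu_n\in Y$ be the distribution of $(r\res a,\sigma_n(r)^\frown0^\omega)$. For
$\nu\in Y$, let $\hat\nu$ be its product with the Lebesgue measure on
$2^{\theta\setminus a}$. This is a measure on $2^\theta\times2^\omega$. Set
\[
\varphi_{\xi,j}(\nu)=\hat\nu\{(r,w):z_\xi(r)\res j=w\res j\},\qquad
\varphi_\xi(\nu)=\hat\nu\{(r,w):z_\xi(r)=w\}.
\]
Then $\varphi_{\xi,j}$ decreases to $\varphi_\xi$ as $j\to\infty$.

Each $\varphi_{\xi,j}$ is continuous. To see this, approximate
$r\mapsto z_\xi(r)\res j$, up to a set of measure $\varepsilon$, by a map that
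depends on finitely many coordinates. The corresponding function on $Y$ is
continuous. It is uniformly within $\varepsilon$ of $\varphi_{\xi,j}$, because all
$\hat\nu$ have first marginal $\Leb$. These approximations can be chosen in any
model containing the code of $z_\xi$. So $(\varphi_{\xi,j}:j\in\omega)$ has a code
that appears before $\alpha$.

Let $C\subseteq Y$ be given by Lemma \ref{lem:BC} for the sequence $(\nu_n)$. For
each $\nu\in Y$, the graphs of the $z_\xi$ are pairwise disjoint modulo
$\hat\nu$--null sets. So $\varphi_\xi(\nu)>0$ for only countably many $\xi$. Fix a
$\xi$ such that $\varphi_\xi$ vanishes on $C$. The lemma applies to
$O_{n,j}=\{\nu:\varphi_{\xi,j}(\nu)<2^{-n}\}$. So for almost all $n$,
\[
\Leb\{r:z_\xi(r)\res x(n)=\sigma_n(r)\}=\varphi_{\xi,x(n)}(\nu_n)<2^{-n}.
\]
By the Borel--Cantelli lemma, $\bB_\theta$ forces that $\dot z_\xi$ extends only
finitely many $\dot\sigma_n$, a contradiction.
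\end{proof}

This gives the preservation of ``old reals are not null'' together with BC, for any
value of $\fb$:

\begin{Cor}\label{cor:nonnull}
Assume GCH, and let $\kappa\geq\aleph_2$ be regular. There are a cofinality
preserving extension $V^*$ satisfying CH and a ccc extension $W^*$ of $V^*$ such
that in $W^*$, BC holds, $\fb=2^{\aleph_0}=\kappa$, and $2^\omega\cap V^*$ is not
null.
\end{Cor}

\begin{proof}
Construct $W$ with $\mu=\kappa$. Let $r$ be $\bB_{\omega_1}$--generic over $W$, and
set $V^*=V_1[r]$ and $W^*=W[r]$. Since $r$ is also generic over $V_1$, the model
$V^*$ satisfies CH. It is an intermediate model of the ccc extension $W^*$ of
$V_1$, so the quotient forcing is ccc.

Measure algebras are ccc and $\omega^\omega$--bounding, so $\fb=\kappa$ is
preserved, and the continuum does not change. A null set of $W^*$ is covered by one
coded in $W[r\res\beta]$ for some $\beta<\omega_1$. The next $\omega$ bits of $r$
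form a real of $V^*$ outside this set.
\end{proof}

\section*{The Table of Models}\label{table}
\addcontentsline{toc}{section}{The Table of Models}

Start with GCH and a regular $\kappa=\mu\geq\aleph_2$. All of the following models
satisfy BC. The last two come from Theorem \ref{thm:main}.

\begin{center}
\begin{tabular}{l|ccccc}
&$\cov(\mathcal M)$&$\cov(\mathcal N)$&$\non(\mathcal N)$&$\fb=\fd$&$2^{\aleph_0}$\\
\hline
Laver \cite{Laver,JS}&$\aleph_1$&$\aleph_1$&$\aleph_1$&$\aleph_2$&$\aleph_2$\\
Mathias \cite{Baumgartner}&$\aleph_1$&$\aleph_1$&$\aleph_2$&$\aleph_2$&$\aleph_2$\\
Laver, then $\bB_\kappa$ \cite{JSW}&$\aleph_1$&$\kappa$&$\aleph_1$&$\aleph_2$&$\kappa$\\
\hline
$W$&$\aleph_1$&$\aleph_1$&$\kappa$&$\kappa$&$\kappa$\\
$W$, then $\bB_\kappa$&$\aleph_1$&$\kappa$&$\aleph_1$&$\kappa$&$\kappa$
\end{tabular}
\end{center}

In the terminology of \cite{KS}, the extension in Corollary \ref{cor:nonnull}
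preserves the positivity of the ground model $V^*$. It does not preserve all
positive sets, since the Mathias reals make $2^\omega\cap V$ null. We do not know
whether BC and $\fb>\aleph_2$ can be forced over a model of CH while preserving the
outer measure of all sets.

\end{document}
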